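# Long time dynamics of defocusing wave equations with potential in all dimensions, below and above the energy critical power

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, in every dimension $d\ge3$ and without symmetry, that finite energy solutions of the defocusing energy critical wave equation with a decaying potential approach the set of steady states modulo a free wave. We also prove attraction to steady states for all subcritical powers $p>d/(d-2)$, and in three dimensions for all supercritical powers, where the result covers weak solutions. For generic potentials the limit is a single steady state. For radial solutions and odd integer powers this holds for every radial potential.

## 1. Introduction

Fix $d\ge3$, $p>d/(d-2)$ and $\beta>2$. Let $Y$ be the space of $V\in C(\mathbb R^d)$ with $\sup(1+|x|)^\beta|V(x)|<\infty$. This paper concerns the equation
$$\partial_{tt}u-\Delta u-V(x)u+|u|^{p-1}u=0\quad\text{in }(0,\infty)\times\mathbb R^d,\tag{1.1}$$
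with $V\in Y$ and data in $\mathcal H=(\dot H^1\cap L^{p+1})\times L^2$. Write $\vec u=(u,u_t)$ and $p_*=\frac{d+2}{d-2}$, and let $\Sigma\subset\dot H^1\cap L^{p+1}$ be the set of steady states.

For $p\le p_*$ all data have a unique global *energy solution*. For larger $p$ we use *suitable weak solutions*, which satisfy the local conservation laws up to a defect of the right sign (Section 2). They exist for all data, and they include every global classical solution that is bounded in $\mathcal H$.

**Theorem 1.1.** *Let $V\in Y$ and assume one of the following.*

- *(A) $p\le p_*$, and $u$ is an energy solution.*
- *(B) $d=3$, $p>3$ is arbitrary, and $u$ is a suitable weak solution.*
- *(C) $V$ is radial and $u$ is a radial suitable weak solution. In this case $Y$ and $\Sigma$ stand for their radial subsets.*

*Then for every $c<1$,*
$$\lim_{t\to\infty}\inf_{Q\in\Sigma}\Big(\|\nabla_{t,x}(u(t)-Q)\|_{L^2(|x|<ct)}+\|u(t)-Q\|_{L^{p+1}(\mathbb R^d)}\Big)=0.\tag{1.2}$$
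*If $p=p_*$ in (A), or $p>p_*$ in (C), there is a finite energy free wave $u^L$ with*
$$\lim_{t\to\infty}\inf_{Q\in\Sigma}\|\vec u(t)-(Q,0)-\vec u^L(t)\|_{\dot H^1\times L^2}=0.\tag{1.3}$$
*The set $\Sigma$ is finite for $V$ in a dense open subset of $Y$. In case (C) with $p$ an odd integer, it is finite for every $V$. Whenever $\Sigma$ is finite, these limits hold with one fixed $Q$.*

Jia, Liu and Xu [11] proved (1.3) for $d=3$, $p=5$ and radial $u$ and $V$, with a single limit for generic $V$. Their proof uses the channels of energy of Duyckaerts, Kenig and Merle [8]. With Schlag they later constructed the center-stable manifolds [12, 13], and they left the nonradial large data problem open. Duyckaerts and Yang [9] treated radial superquintic waves outside a ball. For the focusing equation without symmetry, convergence to fixed profiles can fail [6].

The emphasis here is on the range of dimensions and powers. When $p\ne p_*$ there is no scale invariant theory in the energy space. When $p>p_*$ neither regularity nor uniqueness is available. We therefore use neither channels of energy nor profile decompositions.

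The proof has three steps.

1. A Morawetz multiplier with a moving radius shows that every weak limit $U$ of time translates of $u$ decays almost like $|x|^{2-d}$. This is related to Shen's inward/outward energy theory [17].
2. We show that the oscillation of $U$ in time vanishes outside a ball. Using the defocusing sign, we bound the rough part of the nonlinearity by a power *greater than one* of the oscillation. Combined with a Carleman estimate for $L^1$ sources, this multiplies the rate of decay by a fixed factor at each iteration.
3. We continue into the ball. In cases (A) and (C) we use the Kenig–Ruiz–Sogge inequality [15]. In case (B) we use a nonlinear weighted identity.

The weight $(|x|^2-t^2)^{m/2}$ in the second step, and the use of the sign of a nonlinearity in a Carleman estimate, are due to Alexakis and Shao [2]. Unique continuation from infinity was used to exclude time periodic solutions in [1].

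Three things are not proved: the range $p\le d/(d-2)$, the nonradial case $p>p_*$ in dimensions $d\ge4$ (where only the third step is missing), and (1.3) outside the stated cases.

Section 2 contains the tools, Section 3 the exterior estimates and the free wave, Section 4 the rigidity argument, and Section 5 the proof of Theorem 1.1. Appendix A treats the steady states and Appendix B the Carleman estimate.

## 2. Some technical lemmas

Put $f(u)=|u|^{p-1}u$, $F(u)=|u|^{p+1}/(p+1)$, $r=|x|$, $\partial=(\partial_t,\nabla)$ and $\Box=\partial_t^2-\Delta$. Let $\nabla_\perp$ be the angular part of $\nabla$, and set
$$e(u)=\tfrac12|\partial u|^2+F(u),\qquad \tilde e(u)=e(u)+u^2/r^2 .$$
We use Hardy's inequality on $\mathbb R^d$ and outside balls without comment. Since $(p-1)(d-2)>2$, we can fix $\delta\in(0,1/8]$ such that
$$\mu:=d-2-\delta/2,\quad \gamma:=d-1-\delta,\quad 3\delta\le\beta-2,\quad (p-1)\mu-2\ge4(p+1)\delta .\tag{2.1}$$
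Constants $c,C,A$ may depend on these parameters, on $V$ and on the solution.

**Definition.** A *suitable weak solution* is a distributional solution of (1.1), with $\vec u$ bounded and weakly continuous in $\mathcal H$, for which
$$\partial_t(e(u)+\mathsf e)+\operatorname{div}(-u_t\nabla u+\mathsf j)=Vuu_t,\tag{2.2}$$
$$\partial_t(-u_t\nabla u+\mathsf j)+\operatorname{div}\Big(\nabla u\otimes\nabla u+\big(\tfrac12u_t^2-\tfrac12|\nabla u|^2-F(u)\big)I+\mathsf S\Big)=-Vu\nabla u .\tag{2.3}$$
The *defect* $(\mathsf e,\mathsf j,\mathsf S)$ consists of a scalar, a vector and a symmetric matrix Radon measure. We require $\mathsf e(J\times\mathbb R^d)\le C|J|$ for all intervals $J$, and
$$|\mathsf j|\le\mathsf e,\qquad \operatorname{tr}\mathsf S\le C\mathsf e,\qquad |\operatorname{tr}\mathsf S-\mathsf e|\,I\le C\,\mathsf S .\tag{2.4}$$

Thus $\mathsf S\ge0$ and $\mathsf e\approx\operatorname{tr}\mathsf S$. Also $|\operatorname{tr}\mathsf S-\mathsf e|\le C\mathsf S_\perp$, where $\mathsf S_\perp=\operatorname{tr}\mathsf S-\mathsf S_{rr}$.

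Statements at fixed time that involve the defect hold for almost every time. Functions of $t$ with locally bounded derivative are identified with their continuous representatives. Upper bounds on $\int\phi\,e(u(t))$ with $\phi\ge0$ extend to every $t$ by weak lower semicontinuity.

We first recall the Cauchy theory. Let $q=\frac{2(d+1)}{d-1}$ and $Z=L^q_t\dot B^{1/2}_{q,2}$.

**Lemma 2.1.** *Let $p\le p_*$. All data in $\mathcal H$ have a unique global solution with $\vec u\in C(\mathbb R;\mathcal H)$ and $u\in L^{2(d+1)/(d-2)}_{\rm loc}$. It has finite speed of propagation and is suitable with zero defect. Its $L^{2(d+1)/(d-2)}$ norms on unit balls of space-time are uniformly bounded. If $p=p_*$, it lies in $Z$ on bounded time intervals.*

The conserved energy controls the $\mathcal H$ norm, because $\int Vu^2\le\int(\frac14|\nabla u|^2+\frac12F(u))+C$. For $p<p_*$ the lemma is the subcritical theory [10]. For $p=p_*$ and $V=0$ see [18]. In that case the Strichartz norms are bounded by a function of the energy [3, 16]. On intervals of a fixed short length, $Vu$ is small in $L^1L^2$. It is handled, as in [11, Lemma 2.2], by the stability theory of [14] and [5].

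For $p=p_*$ we also need the Strichartz estimates and the standard bound
$$\|f(v)\|_{L^{q'}\dot B^{1/2}_{q',2}}\le C\|v\|_{L^\infty L^{p+1}}^{\frac{p-1}{d-1}}\|v\|_Z^{p-\frac{p-1}{d-1}} ,\tag{2.5}$$
which follows from the chain rule and interpolation.

**Lemma 2.2.** *(i) All data in $\mathcal H$ have a global suitable weak solution, which is radial if $V$ and the data are.*

*(ii) Let $u$ be suitable on $(0,\infty)$ and $t_n\to\infty$. Along a subsequence, $\vec u(t_n+t)\rightharpoonup\vec U(t)$ for each $t$, where $U$ is suitable on $\mathbb R$. The densities in (2.2) and (2.3), defects included, converge as measures.*

We call $U$ a *limiting solution*.

**Proof.** In (ii) let $u_n=u(t_n+\cdot)$ and $f_n=f$. In (i) follow Strauss [19]: put $p_0=d/(d-2)$, replace $f$ for $|u|>n$ by $f_n(u)=n^{p-p_0}|u|^{p_0-1}u$, and let $u_n$ be the resulting global solution.

In both cases the primitive $F_n$ satisfies $(p_0+1)F_n\le uf_n\le(p+1)F_n$, and the energies are bounded. So a subsequence converges in $C_{\rm loc}(L^2_{\rm loc})$, and the nonlinear terms converge in $L^1_{\rm loc}$.

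Let $\mathsf m$, $\nu$, $\nu'$ be the limits of $\partial u_n\otimes\partial u_n$, $F_n(u_n)$, $u_nf_n(u_n)$, minus the corresponding expressions for the limit function. Then $\mathsf m\ge0$ and $\nu\geq 0$, and Fatou's lemma gives $(p_0+1)\nu\le\nu'\le(p+1)\nu$.

Let $\mathsf m'$ be the spatial block of $\mathsf m$. Testing each equation with a cutoff times its own solution gives $\mathsf m_{00}=\operatorname{tr}\mathsf m'+\nu'$. The new defect is therefore
$$\mathsf e=\operatorname{tr}\mathsf m'+\nu'/2+\nu,\qquad \mathsf j_i=-\mathsf m_{0i},\qquad \mathsf S=\mathsf m'+(\nu'/2-\nu)I,$$
and it satisfies (2.4). In (ii) we add the limit of the old defects, noting that (2.4) defines a closed convex cone. ∎

Next we compare a suitable solution $U$ with a static function $P$. Write $W=U-P$. We use one of two choices of a potential $G(x,W)$.

The first is $P=0$ and $G=F(W)$. For the second, let $P,K$ be $C^1$ on an open set, with $\Delta P\in L^\infty_{\rm loc}$, $K>0$ and $K\ge\Lambda_0|P|$. Put
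$$G(x,W)=\chi_0(|W|/K)\,F(P+W),$$
where $\chi_0$ is smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. If $\Lambda_0=\Lambda_0(p)$ is large, direct differentiation gives
$$\begin{gathered}WG_W\ge\tfrac{p+3}2G,\qquad |f(U)-f(P)-G_W|\le CK^{p-1}|W|,\\ |\nabla_xG|\le C\frac{|\nabla P|}KG+C\frac{|\nabla K|}KK^{p-1}W^2 .\end{gathered}\tag{2.6}$$
The first inequality also holds for the first choice.

**Lemma 2.3.** *Let $X(t,x)$ be a vector field and $k(t,x)$ a function, both $C^1$ and compactly supported in $x$. Put*
$$M=\int -W_t(X\cdot\nabla W+kW)+X\cdot\mathsf j,\qquad \mathcal R=\Delta P+VU-f(U)+G_W .$$
*Then*
$$M'=\int\mathcal B+\mathcal T-X\cdot\nabla_xG-\mathcal R\,(X\cdot\nabla W+kW),\tag{2.7}$$
*where $\mathcal T=-W_t(X_t\cdot\nabla W+k_tW)+X_t\cdot\mathsf j$ and*
$$\mathcal B=\partial_iX_j(W_iW_j+\mathsf S_{ij})+(\tfrac12\operatorname{div}X-k)(W_t^2-|\nabla W|^2)+W\nabla k\cdot\nabla W+kWG_W-G\operatorname{div}X .$$

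**Proof.** Multiply $\Box W+G_W=\mathcal R$ by $X\cdot\nabla W+kW$ and integrate by parts. The only product that is undefined for a weak solution is that of (1.1) with $X\cdot\nabla U$, and (2.3) prescribes its value. The equation can be tested against $kW\in H^1\cap L^{p+1}$ and against $X\cdot\nabla P\in H^1\cap L^\infty$. What remains is the chain rule for $F(P+W)-G(x,W)$, which is $C^1$ and vanishes for large $|W|$. ∎

The multipliers used below are not compactly supported. They are admitted by truncation, using finite energy and Hardy's inequality, or exponential decay in Lemma 4.5.

**Lemma 2.4.** *There are $\epsilon>0$ and functions $h,k,b$ of $r>0$ and $L\ge1$ with the following properties. We have $h\approx\min(r/L,1)^\gamma$ and $r|k|+r^2|b|\le Ch$. For $r\le L$ the derivatives obey the corresponding scale invariant bounds. If $X=hx/r$, $L=L(t)$, $|L'|\le2\epsilon$ and $WG_W\ge\frac{p+3}2G\ge0$, then*
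$$\mathcal B+\mathcal T+\operatorname{div}\Big(bW^2\frac xr\Big)\ge c\,\omega\Big(|\partial W|^2+\frac{W^2}{r^2}+G+\mathsf e\Big)+c\,\frac hr(G+\mathsf S_\perp),\tag{2.8}$$
*where $\omega=\frac hr\big(\mathbf 1_{r<L}+\langle r\rangle^{-\delta}\big)$.*

**Proof.** We start with $L=1$. Fix $0<\theta<\min(\frac14,\frac{p-1}8)$. Choose a smooth $\alpha:(-\infty,0]\to[2\theta,\gamma]$, equal to $\gamma$ near $-\infty$ and to $2\theta$ near $0$, with $|\alpha'|+|\alpha''|\le\iota$ small.

For $r<1$, evaluate $\alpha$ at $\log r$ and put $n=(\alpha+d-3)/2\ge\theta$. Define
$$h_0=\exp\Big(-\int_{\log r}^0\alpha\Big),\qquad k_0=(n+1-\theta)\frac{h_0}r,\qquad k_0'+2b_0=2(\alpha-\theta)n\frac{h_0}{r^2}.$$
Then $\mathcal B+\operatorname{div}(b_0W^2x/r)$ equals $h_0/r$ times
$$\begin{aligned}&(\alpha-\theta)\Big(W_r+\frac nrW\Big)^2+\Big(\frac{n(1-\theta)(d-1-\alpha)}2+O(\iota)\Big)\frac{W^2}{r^2}+(1-\theta)|\nabla_\perp W|^2+\theta W_t^2\\&\quad+\alpha\mathsf S_{rr}+\mathsf S_\perp+(n+1-\theta)WG_W-2(n+1)G .\end{aligned}$$
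The last two terms add up to at least $(\frac{p-1}2-2\theta)G$. Since $\alpha\le d-1-\delta$, the whole expression is coercive for small $\iota$.

For $r>1$ put $h_0=1$, $k_0=\frac{d-1}{2r}$ and $b_0=\frac{d-1}{4r^2}$. The same quantity is now
$$\frac1r\Big(|\nabla_\perp W|^2+\mathsf S_\perp+\frac{d-1}2(WG_W-2G)+\frac{(d-1)(d-3)}{4r^2}W^2\Big).$$
At $r=1$ the functions $h_0,k_0$ are continuous, and $b_0$ jumps by $\theta(1-\theta)>0$. The surface term therefore has the good sign.

Now rescale to $h_0(r/L)$, $L^{-1}k_0(r/L)$ and $L^{-2}b_0(r/L)$. The term $\mathcal T$ is supported in $r\le L$, and is absorbed there if $\epsilon$ is small. Finally replace $L$ by $L+\ell$ and average in $\ell$ against a smooth probability density on $(1,\infty)$ that is comparable to $\ell^{-1-\delta}$ at infinity. This removes the corner and produces the term $\langle r\rangle^{-\delta}$ in $\omega$. ∎

## 3. Exterior estimates and existence of the free wave

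Here $u$ is any suitable weak solution on $(0,\infty)$, and $y=r/t$. For a function $g$, or a measure if $s=1$, define
$$[g]_{s,R}=\sup_{t_0}\Big(R^{-d-1}\int_{|t-t_0|<R}\int_{R<r<2R}|g|^s\Big)^{1/s},\qquad \{g\}_{s,m}=\sup_{R\ge1}R^m[g]_{s,R}.$$

**Lemma 3.1.** *We have*
$$\int_{1/\epsilon}^\infty\frac{dt}t\Big(\int_{\epsilon/4<y<\epsilon}(\tilde e(u)+\mathsf e)+\int_{\epsilon/4<y<3}(F(u)+\mathsf S_\perp)\Big)<\infty,\tag{3.1}$$
$$\lim_{R\to\infty}\limsup_{t\to\infty}\int_{R<r<\epsilon t/2}(e(u)+\mathsf e)=0 .\tag{3.2}$$
*Every limiting solution $U$, with its own defect, satisfies*
$$R^2[\tilde e(U)+\mathsf e]_{1,R}\le CR^{-2\mu}\quad(R\ge1),\qquad \lim_{R\to\infty}\sup_t\int_{r>R}(\tilde e(U)+\mathsf e)=0 .\tag{3.3}$$

**Proof.** Use (2.7) and (2.8) with $P=0$, so that $\mathcal R=Vu$. The error is at most $Cr|V|h\,\tilde e(u)$. Outside a fixed ball it is absorbed by the term with $\omega$. Inside that ball $h\le CL^{-\gamma}$. Hence
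$$M'\ge c\int\Big(\omega(\tilde e(u)+\mathsf e)+\frac hr(F(u)+\mathsf S_\perp)\Big)-CL^{-\gamma},\qquad |M|\le C .$$
Take $L=\epsilon t$. Since $\gamma>1$, we obtain (3.1), and the corresponding function $M_*(t)$ converges as $t\to\infty$.

Next take $1\le R\le\epsilon t_0$ and $L(t)=\min(\epsilon t,R+2\epsilon|t-t_0|)$. Then $M=M_*$ outside $(t_0/2,2t_0)$. So, as $t_0\to\infty$ and uniformly in $R$,
$$\int_{t_0/2}^{2t_0}\int\omega(\tilde e(u)+\mathsf e)\le o(1)+CR^{1-\gamma}.\tag{3.4}$$
Replace $R$ by $2R$ and $t_0$ by $t_n+t_0$, and let $n\to\infty$. This gives the first bound in (3.3), because $2\mu=d-3+\gamma$.

Let $\chi$ be nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. By (2.2), the derivative of $\int\chi(r/L)(e(u)+\mathsf e-\frac12Vu^2)$ is $O(\int\omega(\tilde e(u)+\mathsf e))$. Its value at $2t_0$ does not depend on $R$. By (3.4), its values at $t_0$ for the radii $R$ and $\epsilon t_0$ differ by $o(1)+O(R^{1-\gamma})$. Their potential terms differ by $O(R^{2-\beta})$. This proves (3.2), and hence the rest of (3.3). ∎

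**Lemma 3.2.** *For every $c<1$,*
$$\lim_{t\to\infty}\Big(\int_{\epsilon/2<y<c}\tilde e(u)+\int_{y>\epsilon/2}F(u)\Big)=0 .$$

**Proof.** Test (2.2) with a nondecreasing cutoff to the region $r>t+R$. The flux has the good sign, and the potential contributes $O((R+t)^{1-\beta})$. Letting $R\to\infty$ gives
$$\int_{y>1+\eta}(\tilde e(u)+\mathsf e)\to0\quad\text{for every }\eta>0 .\tag{3.5}$$

We now use the dilation identity, as Bahouri and Shatah do in [4]. Let $\phi(y)$ be supported in $[\epsilon/4,3]$, equal to $1$ on $[\epsilon/2,2]$, and nondecreasing for $y<2$. With $X=\phi x$ and $k=\frac{d-1}2\phi$, put $I=t\int\phi(e(u)+\mathsf e)-M$. By (2.2), (2.4) and (2.7),
$$|I'|\le C\int\phi(F(u)+\mathsf S_\perp)+C\int_{\operatorname{supp}\phi'}(\tilde e(u)+\mathsf e)+Ct^{2-\beta}.$$
So $I=o(t)$, by (3.1) and (3.5).

Let $Du=u_r+\frac{d-1}{2r}u$. An integration by parts gives
$$\frac It\ge\int\phi\Big(\frac{1-y}2(u_t^2+|Du|^2)+\frac12|\nabla_\perp u|^2+F(u)+(1-y)\mathsf e\Big)+\frac{d-1}4\int\partial_r\phi\,\frac{u^2}r .$$
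The negative contributions tend to zero by (3.5). Therefore the positive ones do too.

The last integral controls $u/r$ on a shell where $\phi'>0$. Integrating $\partial_r(r^{(d-1)/2}u)=r^{(d-1)/2}Du$ along rays from that shell controls $u/r$, and then $u_r$, on $\epsilon/2<y<c$. ∎

Fix a smooth nondecreasing $\tilde\phi(y)$, equal to $0$ for $y\le\epsilon/2$ and to $1$ for $y\ge3\epsilon/4$, such that $\phi=\tilde\phi^{\,p}$ is smooth.

**Theorem 3.3.** *Assume $p=p_*$ in case (A), or $p>p_*$ in case (C), and let $v=\phi u$. There is a free wave $u^L$ with $\|\vec v(t)-\vec u^L(t)\|_{\dot H^1\times L^2}\to0$.*

**Proof.** We have
$$\Box v=H+\phi Vu-f(\tilde\phi u),\qquad H=[\Box,\phi]u .$$
Here $\|\phi Vu\|_{L^2}\le Ct^{1-\beta}$ is integrable in time. The function $H$ is supported in $\epsilon/2\le y\le3\epsilon/4$, and $t^{1/2}H\in L^2_{t,x}$ by (3.1).

Lemma 2.4 with $G=0$ shows that free waves $\psi$ satisfy
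$$\int_{1/\epsilon}^\infty\frac{dt}t\int_{\epsilon/4<y<\epsilon}\psi_t^2\le C\|\vec\psi(0)\|_{\dot H^1\times L^2}^2 .$$
By duality, the Duhamel integral of $H$ scatters in $\dot H^1\times L^2$. By the Christ–Kiselev lemma [7], it belongs to $Z$, since $q>2$.

In case (C), the radial bound $|u|\le Cr^{-(d-2)/2}$ gives $\|f(\tilde\phi u)\|_{L^2}\le Ct^{1-(p-1)(d-2)/2}$. This is integrable, and we are done.

In case (A), let $T_j=(1+\epsilon/100)^j$. By (3.1) there are times in $[T_{j-1},T_j]$ at which $\int_{\epsilon/4<y<\epsilon}\tilde e(u)\le\sigma_j^2$, with $\sum\sigma_j^2<\infty$. Cut the data off to this shell and solve (1.1) up to time $T_{j+1}$. The solution stays supported where $V$ is small in $L^1L^d$. For large $j$ the small data theory bounds its $Z$ norm by $C\sigma_j$. By finite speed of propagation it equals $u$ on $\{\epsilon/2\le y\le3\epsilon/4,\ T_j\le t\le T_{j+1}\}$.

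Summing in $j$, we get $\tilde\phi u-v\in Z([T,\infty))$ for large $T$. On $[T,T']$, the Strichartz estimates, (2.5) and Lemma 3.2 now give
$$\|v\|_Z\le C+o(1)\,(1+\|v\|_Z)^p,$$
where $o(1)\to0$ as $T\to\infty$, uniformly in $T'$. By continuity $v\in Z([T,\infty))$. So $f(\tilde\phi u)$ has finite dual Strichartz norm, and $v$ scatters. ∎

## 4. Rigidity of limiting solutions

Let $U$ be a limiting solution and put $w_a=U(\cdot+a,\cdot)-U$ for $a\in\mathbb R$. We measure the oscillation of $U$ by
$$N_m=\sup_a\Big(\{w_a\}_{2,m}+\big\{r^2\big(f(U+w_a)-f(U)\big)\big\}_{1,m}\Big).$$
This is nondecreasing in $m$. Set
$$\vartheta=\frac{2p}{p+1}>1,\qquad m^+=\vartheta m-\frac2{p+1}.$$
By (2.1), $m^+\ge m+4\delta$ for $m\ge\mu$. By (3.3) and Hölder's inequality, $\{r^2f(U)\}_{1,\mu^+}<\infty$. Hence $N_\mu<\infty$.

Choose $T_n\to\infty$ so that the time averages of $U$ and $f(U)$ over $[0,T_n]$ converge weakly, to $\bar U$ and $\bar f$. With $g=\bar f-f(\bar U)$,
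$$-\Delta\bar U-V\bar U+f(\bar U)=-g .\tag{4.1}$$
Note that $|f(s)-f(s')|\approx|s|^{p-1}|s-s'|+|s-s'|^p$, and that the right side is convex in $s'$. So Jensen's inequality gives
$$[U-\bar U]_{2,R}+R^2[g]_{1,R}\le CN_mR^{-m}.\tag{4.2}$$

The next lemma bounds the energy of the oscillation by these weak norms.

**Lemma 4.1.** *There are constants $R_1,C_1,A_1,C,A$ such that, for all $a$, $m\ge\mu$, $R\ge R_1$ and $0<\eta\le1$,*
$$R^2\Big[\,U_t^2+|\nabla w_a|^2+\mathsf e+F(U)\mathbf 1_{|U|>K_\eta}\Big]_{1,(1+\eta)R}\le C\eta^{-A}(N_mR^{-m})^2,$$
*where $K_\eta=C_1\eta^{-A_1}r^{-\mu}$.*

**Proof.** *Step 1: a comparison function.* Let $P$ minimize $\int_{r>R}\frac12|\nabla P|^2-\frac12VP^2+F(P)$ subject to $P=\bar U$ on $r=R$. For large $R_1$ the functional is coercive by Hardy's inequality. Thus $P$ is a steady state in $r>R$, and (3.3) gives
$$\int_{r>R}\tilde e(P)\le C\int_{r>R}\tilde e(\bar U)\le CR^{d-2-2\mu}.$$

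By Kato's inequality, $-\Delta|P|\le|V||P|$. Also
$$(-\Delta-|V|)\,r^{-\mu}\ge c\,r^{-\mu-2}\qquad(r\ge R_1).\tag{4.3}$$
Use the local supremum estimate for $r<4R$, comparison with $r^{-\mu}$ for $r>2R$, and interior gradient estimates. With $\lambda=1-R/r$, this gives
$$|P|+r|\nabla P|\le C\lambda^{-A_1}r^{-\mu}.$$

Let $z=\bar U-P$. Test the difference of the equations for $\bar U$ and $P$ with $r^{-\mu}z/\sqrt{z^2+\varepsilon^2}$ and let $\varepsilon\to0$. Monotonicity of $f$ and (4.3) give $\int_{r>R}r^{-\mu-2}|z|\le C\int_{r>R}r^{-\mu}|g|$. Since $m+\mu>d-2$, (4.2) yields
$$\|z\|_{L^1(R<r<2R)}\le CR^d\,N_mR^{-m}.\tag{4.4}$$

*Step 2: the multiplier.* Let $W=U-P$ and $K=\Lambda\lambda^{-A_1}r^{-\mu}$, with $\Lambda$ large. Then $|\mathcal R|\le C(|V|+K^{p-1})|W|$ by (2.6).

Let $\zeta(r)$ increase from $0$ at $(1+\eta/2)R$ to $1$ at $(1+\eta)R$, with $|\zeta^{(j)}|\le C_j(\eta R)^{-j}$. Put $\phi=\zeta^{2d+4}$ and $L=4R+\epsilon|t-t_0|$. Apply (2.7) with the multipliers $\phi hx/r$ and $\phi k+\frac12\phi'h$. Compared with $\phi(\mathcal B+\mathcal T)$, the additional terms are
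$$\phi'h\big(W_r^2+\mathsf S_{rr}+\tfrac12WG_W-G\big)+\big(\phi'k+\tfrac12(\phi'h)_r\big)WW_r-\tfrac12\phi'h_tWW_t .$$
The first is nonnegative. We integrate the second by parts, and do the same with the divergence in (2.8). We apply the Cauchy–Schwarz inequality to the third.

The part of $X\cdot\nabla_xG$ that contains $\nabla P$ is at most $C\Lambda^{-1}\phi hG/r$. It is absorbed by choosing $\Lambda$ large. On $r\ge2R$ the remaining errors are at most $Chr^{-1-3\delta}(|\nabla W|^2+W^2/r^2)$. They are absorbed by then choosing $R_1$ large. On $r\le2R$ we use the Cauchy–Schwarz inequality again. The result is
$$M'\ge c\int\phi\,\omega\big(|\partial W|^2+G+\mathsf e\big)-C\eta^{-A}\Big(\frac RL\Big)^\gamma R^{-3}\int_{R<r<2R}\zeta^{2d+1}W^2 .\tag{4.5}$$

*Step 3: interpolation.* Rescale the shell $R<r<2R$ to unit size and call the last integral $I$. The Hölder and Sobolev inequalities give
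$$I\le\|\zeta^{d+2}W\|_{L^{2d/(d-2)}}^{\frac{2d}{d+2}}\|W\|_{L^1}^{\frac4{d+2}}\le C\Big(\int\phi|\nabla W|^2+\eta^{-2}I\Big)^{\frac d{d+2}}\|W\|_{L^1}^{\frac4{d+2}} .$$
Hence $I\le\varepsilon\int\phi|\nabla W|^2+C(\varepsilon\eta)^{-A}\|W\|_{L^1}^2$. On this shell $\omega\approx(R/L)^\gamma/R$. So the gradient term is absorbed in (4.5) when $\varepsilon$ is a small constant times a suitable power of $\eta$.

By the second part of (3.3), $M(t)\to0$ as $|t|\to\infty$. Integrate (4.5) over $\mathbb R$, write $W=(U-\bar U)+z$, and use (4.2), (4.4) and $\gamma>1$. We obtain
$$\iint\phi\,\omega\big(|\partial W|^2+G+\mathsf e\big)\le C\eta^{-A}R^{d-2}(N_mR^{-m})^2 .$$
On the required space-time box, $\phi\omega\approx1/R$. Moreover $G=F(U)$ where $|U|\ge3K$. Since $t_0$ is arbitrary and $P$ is static, the lemma follows. ∎

For the Carleman estimate let $\mathcal C=\{|t|<r\}$, $\rho=(r^2-t^2)^{1/2}$ and $\kappa=\delta/(2d+2)$. For $m\ge\mu-\kappa$, and $w$ vanishing on $r\le1$, put
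$$\|w\|_m^2=\sup_{t_0}\int_{\mathcal C}(\rho/r)^3\rho^{2m-d-1}\,w(t_0+t,x)^2\,dx\,dt .$$
The weight is at most $r^{2m-d-1}$, and is comparable to it when $|t|<r/(2\sqrt m)$. Splitting into shells of relative width $1/m$, and into time intervals of relative length $1/(2\sqrt m)$, gives
$$\|w\|_m\le Cm\{w\}_{2,m+\kappa/2},\qquad \{w\}_{2,m}\le Cm\|w\|_m .\tag{4.6}$$

**Lemma 4.2.** *Let $m\ge\mu$ and $0<\varepsilon\le1/m$. Suppose that $w\in H^1_{\rm loc}$ vanishes for $r\le1$, and that*
$$|\Box w|\le Br^{-2-3\delta}|w|+H,\qquad \{w\}_{2,m+3/4}+\{w_t\}_{2,m+3/4}<\infty .$$
*Then, with $C$ independent of $m$, $\varepsilon$, $B$ and $w$,*
$$\|w\|_m\le\frac{CB}m\min\big(\|w\|_m,\|w\|_{m-\kappa}\big)+Cm\Big(\varepsilon\{r\partial w\}_{2,m-\kappa}+\varepsilon^{-\frac{d+1}2}\{r^2H\}_{1,m+3\delta}\Big).$$

The proof is in Appendix B. The stronger decay of $w$ is assumed only qualitatively, which is essential below.

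**Theorem 4.3.** *For all $d\ge3$ and $p>d/(d-2)$, and every limiting solution $U$, both $U_t$ and the defect vanish outside some cylinder $\{r\le R\}$.*

**Proof.** Let $R_2=3R_1$. Let $\chi(r)$ be a cutoff equal to $0$ for $r\le2R_1$ and to $1$ for $r\ge R_2$. With $H_\eta=|U|^p\mathbf 1_{|U|>K_\eta}$ we have
$$|f(U+w_a)-f(U)|\le CK_\eta^{p-1}|w_a|+CH_\eta+CH_\eta(\cdot+a).\tag{4.7}$$
So $\chi w_a$ satisfies the differential inequality of Lemma 4.2 with
$$B=C\eta^{-A},\qquad H=CH_\eta+CH_\eta(\cdot+a)+|[\Box,\chi]w_a| .$$

Use Lemma 4.1 and Hölder's inequality for $R\ge R_2$, and the energy bound for $R\le R_2$. For $m\ge\mu$, uniformly in $a$, this gives
$$\begin{aligned}\{r\partial(\chi w_a)\}_{2,m}&\le C\eta^{-A}(1+\eta)^mN_m+CR_2^m,\\ \{r^2H\}_{1,m^+}&\le C\eta^{-A}(1+\eta)^{m^+}N_m^\vartheta+CR_2^{m^+}.\end{aligned}\tag{4.8}$$
Put $N_m'=\sup_a\|\chi w_a\|_m$. From (4.6) and (4.7),
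$$N_m\le Cm\eta^{-A}N_m'+C\sup_a\{r^2H\}_{1,m}+CR_2^m .\tag{4.9}$$

*Step 1: all $N_m$ are finite.* Take $\eta=1$ and assume $N_m<\infty$. By Lemma 4.1, $\{U_t\}_{2,m+1}<\infty$. So for each fixed $a$, both $w_a=\int_0^aU_t(\cdot+s)\,ds$ and $\partial_tw_a$ decay at the rate $m+1$. The bound on $w_a$ is not uniform in $a$, but it suffices to apply Lemma 4.2 at the exponent $m_1=m+\kappa/2$.

In that lemma use $\|\cdot\|_{m_1-\kappa}$ in the minimum. Since $m_1+3\delta\le m^+$, the right side is bounded *uniformly in $a$*, by (4.6) and (4.8). Hence $N'_{m_1}<\infty$, and $N_{m_1}<\infty$ by (4.9). Induction from $m=\mu$ completes the step.

*Step 2: $N_m$ grows at most exponentially along a sequence.* Let $m$ be large. Take $\eta=m^{-c}$, with $c\in(0,1)$ so small that $CB/m\le\frac12$. The first term in Lemma 4.2 can then be absorbed.

Write $\Gamma_m$ for any factor of the form $\exp(Cm^{1-c})$. Define $m^-$ by $(m^-)^+=m+3\delta$, and put $s_m=(N_{m^-})^\vartheta+R_2^m$. Lemma 4.2, (4.8) and (4.9) give
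$$N_m\le\Gamma_m\big(\varepsilon N_m+\varepsilon^{-\frac{d+1}2}s_m\big).$$
Choosing $\varepsilon=\min(1/m,1/(2\Gamma_m))$ yields $N_m\le\Gamma_ms_m$, with a larger constant in $\Gamma_m$.

Take $m_0$ large and define $m_{j+1}$ by $m_{j+1}^-=m_j$. Then $m_j\approx\vartheta^j$ and $m_{j+1}\le\vartheta m_j$. The numbers $\ell_j=\log\max(N_{m_j},R_2^{m_j})$ satisfy
$$\ell_{j+1}\le\vartheta\ell_j+C\vartheta^{(1-c)j}.$$
Thus $\vartheta^{-j}\ell_j$ is bounded, and $N_{m_j}\le R_3^{m_j}$ for some $R_3$. For $R>\max(R_1,R_3)$, let $j\to\infty$ in Lemma 4.1. ∎

It remains to enter the cylinder.

**Lemma 4.4.** *In cases (A) and (C), $U_t=0$.*

**Proof.** We have $|\Box w_a|\le\mathcal V|w_a|$ with $\mathcal V\in L^{(d+1)/2}_{\rm loc}(\{x\ne0\})$. This follows from Lemma 2.1 in case (A), and from the radial Sobolev bound in case (C). Also $w_a\in H^1_{\rm loc}\subset L^q_{\rm loc}$.

We use the inequality of Kenig, Ruiz and Sogge [15, Theorem 2.1]: for every real linear form $\ell$ on $\mathbb R^{1+d}$ and every compactly supported $v\in L^q$,
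$$\|e^{\ell}v\|_{L^q}\le C(d)\,\|e^{\ell}\Box v\|_{L^{q'}}.\tag{4.10}$$

Suppose $w_a\ne0$. After a time translation, Theorem 4.3 shows that $|x|^2-t^2/2$ attains a positive maximum on $\operatorname{supp}w_a$, at a point $(t_0,x_0)$ with $x_0\ne0$.

Let $\xi$ be space-time coordinates centered at this point, $\langle\cdot,\cdot\rangle$ the Minkowski product of signature $(-,+,\dots,+)$, and $n=(t_0/2,x_0)$. On the support,
$$2\langle n,\xi\rangle+\tfrac34\langle\xi,\xi\rangle\le-\tfrac14|\xi|^2 .$$
Choose $b$ with $\langle n,b\rangle=3/8$ and make the conformal change of variables
$$\xi'=\frac{\xi+b\langle\xi,\xi\rangle}{1+2\langle b,\xi\rangle+\langle b,b\rangle\langle\xi,\xi\rangle}.$$
After multiplication by the conformal factor, $w_a$ becomes a function $\tilde w$ that satisfies an inequality of the same kind near $0$. It is supported in $\{\langle n,\xi'\rangle\le-c|\xi'|^2\}$.

Apply (4.10) with $\ell=\tau\langle n,\xi'\rangle$ to $\chi\tilde w$. Here $\chi=1$ near $0$, and its support is so small that the potential term is absorbed. The commutator term is $O(e^{-c'\tau})$. Letting $\tau\to\infty$ shows that $\tilde w=0$ near $0$, a contradiction. ∎

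**Lemma 4.5.** *In case (B), $U_t=0$.*

**Proof.** *Step 1: $\bar U$ is bounded.* Let $\sigma=(|x-x_0|^2+\varepsilon^2)^{1/2}$. Use (2.7) with $P=0$, $X=\nabla\sigma$ and $k=\frac12\Delta\sigma$, which is the classical Morawetz multiplier. Since $-\Delta^2\sigma=15\varepsilon^4\sigma^{-7}$, we get
$$M'\ge\tfrac{15}4\int\varepsilon^4\sigma^{-7}U^2-C,\qquad |M|\le C,$$
uniformly in $x_0$ and $\varepsilon$. Average over $[0,T_n]$, let $n\to\infty$, and then let $\varepsilon\to0$. This gives $\bar U\in L^\infty$.

*Step 2: $\bar U$ is a steady state.* By Theorem 4.3, the functions $w=U-\bar U$ and $g$ and the defect are supported in $r\le R$. For $m\ge1$ set
$$P=(4m^2-\Delta)^{-1}\big(4m^2\bar U+V\bar U-f(\bar U)\big),\qquad z=\bar U-P .$$
Then $|P|+|z|\le C$ and $|\nabla P|\le Cm$, with $C$ independent of $m$, and $\Delta P$ is bounded. By (4.1), $(4m^2-\Delta)z=-g$. So $z$ and $\nabla z$ are $O(e^{-2mr})$ at infinity.

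Let $W=U-P=w+z$. Choose a constant $K\ge\Lambda_0\|P\|_\infty+2\|z\|_\infty$, independent of $m$, so large that $|\nabla_xG|\le\frac{p-1}2mG$. This is possible by (2.6). We have
$$\mathcal R=-4m^2z+Vw-\big(f(U)-f(\bar U)-G_W\big),\qquad\text{and hence}\qquad|\mathcal R+4m^2z|\le C|w| .$$
Indeed, if $|W|\le K$ then $G_W=0$ and $U$ is bounded. If $|W|>K$ then $|w|\ge K/2$ and the bracket is bounded.

Use (2.7) with $X=e^{2mx_1}(1,0,0)$ and $k=me^{2mx_1}$. The terms containing $G$ add up to $e^{2mx_1}\big(m(WG_W-2G)-\partial_{x_1}G\big)\ge0$. The defect term is also nonnegative. With $v=e^{mx_1}w$, $\zeta=e^{mx_1}z$ and $L^2(\mathbb R^3)$ norms, we obtain
$$M'\ge2m\|\partial_1(v+\zeta)\|^2+4m^2\int\zeta\,\partial_1(v+\zeta)-C\|v\|\,\|\partial_1(v+\zeta)\| .$$
Now $\int\zeta\,\partial_1\zeta=0$, and $\|v\|\le2R\|\partial_1v\|$ by Poincaré's inequality. Fix $m$ large. Then
$$M'\ge\|\partial_1v\|^2+\|\partial_1\zeta\|^2+\int\big(2m\,\partial_1\zeta+4m^2\zeta\big)\partial_1v .\tag{4.11}$$
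The function $M$ is bounded, and the averages of $v$ over $[0,T_n]$ tend weakly to zero. Averaging (4.11) therefore gives $\partial_1\zeta=0$. Hence $z=0$ and $g=0$.

*Step 3: conclusion.* Now $W=w$, and (4.11) reads $M'\ge c\|w\|^2$. So $w\in L^2(\mathbb R^{1+3})$.

Apply (2.7) once more, with $X=x$ and $k=1$. We have $WG_W-3G\ge\frac{p-3}2G$. After enlarging $K$, this absorbs $x\cdot\nabla_xG$. It follows that
$$\iint(|\partial w|^2+\mathsf e)\le C+C\iint w^2<\infty .$$
Consequently the function $M$ in (4.11) is integrable on $\mathbb R$. It is also monotone, so it vanishes identically. Hence $w=0$. ∎

## 5. Proof of main result

Let $t_n\to\infty$, and pass to a limiting solution $U$. By Lemmas 4.4 and 4.5, $U=Q\in\Sigma$.

Steady states are bounded and lie in $H^2_{\rm loc}$ (Appendix A), so they satisfy (2.2) and (2.3) without defect. The defect of $U$ therefore obeys
$$\partial_t\mathsf e+\operatorname{div}\mathsf j=0,\qquad \partial_t\mathsf j+\operatorname{div}\mathsf S=0,$$
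and it is supported in a cylinder. Its mass $E_0=\int\mathsf e$ is constant. The bounded function $\int x\cdot\mathsf j$ has derivative $\int\operatorname{tr}\mathsf S\ge cE_0$. So the defect is zero.

Let $0\le\psi\in C_c^\infty(\mathbb R^d)$. By (2.2), the functions $t\mapsto\int\psi\,(e(u)+\mathsf e)(t_n+t)$ are uniformly Lipschitz. They converge in distributions to $\int\psi\,e(Q)$, and hence locally uniformly. Thus
$$\limsup_{n\to\infty}\int\psi\,e(u(t_n))\le\int\psi\,e(Q).$$
Together with weak convergence, this gives $\vec u(t_n)\to(Q,0)$ strongly in $(H^1\cap L^{p+1})\times L^2$ on every ball.

By (3.2) and Lemma 3.2, the convergence holds in the norms of (1.2). Since the sequence $t_n$ was arbitrary, (1.2) follows.

Under the hypotheses of Theorem 3.3, write
$$\partial(u-v-Q)=(1-\phi)\,\partial(u-Q)-\phi\,\partial Q-u\,\partial\phi .$$
Along $t_n$ each term tends to zero in $L^2$, the last one by Lemma 3.2. Theorem 3.3 now gives (1.3).

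The finiteness statements are Theorem A.1. The set of weak limit points of the bounded, weakly continuous curve $u(t)$ is connected and is contained in $\Sigma$. When $\Sigma$ is finite, it is a single point. ∎

## Appendix A. The elliptic problem

**Theorem A.1.** *The set $\Sigma$ is finite for $V$ in a dense open subset of $Y$, and the same holds in the radial class. If $p$ is an odd integer, every radial $V\in Y$ has finitely many radial steady states.*

**Proof.** Testing the equation with $Q$ bounds $\Sigma$ in $\dot H^1\cap L^{p+1}$. Kato's inequality, the local supremum estimate and (4.3) then bound it in $\mathcal X=\langle x\rangle^{-\mu}C_b(\mathbb R^d)$, locally uniformly in $V$. So $\Sigma$ is the zero set in $\mathcal X$ of the $C^1$ map
$$\Phi(Q,V)=Q-(-\Delta)^{-1}\big(VQ-f(Q)\big).$$
By (2.1), $\Phi(\cdot,V)$ and $\partial_Q\Phi$ are compact perturbations of the identity. Thus $\Sigma$ is compact and depends upper semicontinuously on $V$.

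Let $\Omega$ be the set of potentials for which $\partial_Q\Phi$ is invertible at every steady state. Then $\Omega$ is open, and $\Sigma$ is finite for $V\in\Omega$.

Density follows by transversality, as in [11]. Multiplying $V$ by a number close to $1$, we may assume invertibility at $Q=0$. At a steady state $Q\ne0$, the range of $\partial_Q\Phi$ is the common kernel of the functionals
$$\varphi\mapsto\int(V-f'(Q))\,\psi\varphi,\qquad\psi\in\ker\partial_Q\Phi .$$
On $(-\Delta)^{-1}(aQ)$, with $a\in C_c$, such a functional equals $\int aQ\psi$. By elliptic unique continuation, $Q\psi\not\equiv0$ when $\psi\ne0$.

By compactness there is therefore a finite dimensional space $E\subset C_c$ such that $(Q,a)\mapsto\Phi(Q,V+a)$ is a submersion at all its zeros with $a\in E$ small. These zeros form a $C^1$ manifold of dimension $\dim E$. Sard's theorem, applied to its projection to $E$, gives arbitrarily small $a$ with $V+a\in\Omega$. The radial case is identical.

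Finally let $p$ be an odd integer and work with radial functions. Then $\Phi$ is a polynomial in $Q$. By ODE uniqueness, $Q\mapsto Q(0)$ is a homeomorphism of $\Sigma$ onto a compact set $\mathcal A\subset\mathbb R$. For the same reason, $\psi\mapsto\psi(0)$ is injective on $\ker\partial_Q\Phi$.

Near a degenerate $Q$, the Lyapunov–Schmidt reduction therefore gives one analytic equation for the variable $Q(0)$. So every point of $\mathcal A$ is isolated or interior. The set of accumulation points of $\mathcal A$ is then open, closed and bounded in $\mathbb R$, and hence empty. ∎

## Appendix B. Proof of Lemma 4.2

By translation we may take $t_0=0$. We may also assume $H=0$ for $r<1$. Let $\|\cdot\|$ be the norm of $L^2(\mathcal C,\rho^{-d-1}dx\,dt)$. The group generated by dilations and proper orthochronous Lorentz transformations acts unitarily on this space and commutes with $\rho^2\Box$. With $S=t\partial_t+x\cdot\nabla$,
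$$-\rho^2\Box=S^2+(d-1)S+\mathcal L,$$
where $\mathcal L$ is a signed sum of squares of the Lorentz generators.

*Step 1: smoothing.* Let
$$J_\varepsilon w(t,x)=\int\varphi_\varepsilon(\xi)\,w\big(e^\xi(t,x)\big)\,d\xi,$$
where $\varphi_\varepsilon$ is a mollifier on the Lie algebra, supported in $|\xi|\le c\varepsilon$. As $\varepsilon\le1/m$, these transformations change $\rho^m$ and $r^m$ by bounded factors.

Use the coordinates $t=e^s\sinh\tau$, $x=e^s\cosh\tau\,\theta$, with $\theta\in\mathbb S^{d-1}$. The generators are $\partial_s$, the rotations, and $\theta_i\partial_\tau+\tanh\tau\,\nabla_\theta\theta_i$. They have bounded derivatives of all orders and span the tangent space uniformly.

So, for the measure $ds\,d\tau\,d\theta=\rho^{-2}r^{1-d}dx\,dt$, the operator $J_\varepsilon$ is bounded on $L^1$, and maps $L^1$ to $L^\infty$ with norm $O(\varepsilon^{-d-1})$. It therefore maps $L^1$ to $L^2$ with norm $O(\varepsilon^{-(d+1)/2})$.

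Let $m'\in\{m+\delta,m+2\delta\}$. Then $m'>(d-1)/2$ and $2m'-d+1\ge cm$. Since $\rho^{-d-1}dx\,dt=(r/\rho)^{d-1}ds\,d\tau\,d\theta$, we obtain
$$\begin{aligned}\|\rho^{m'}J_\varepsilon(\rho^2H)\|&\le C\varepsilon^{-\frac{d+1}2}\int_{\mathcal C}\rho^{m'-\frac{d-1}2}r^{-\frac{d-1}2}H\,dx\,dt\\&\le Cm\,\varepsilon^{-\frac{d+1}2}\{r^2H\}_{1,m+3\delta}.\end{aligned}\tag{B.1}$$

*Step 2: the $L^2$ estimate.* Put $\nu=m'-\frac{d+1}2>-1$. For $r\ge1$, the one dimensional Sobolev inequality gives
$$\int_{-r}^r(r^2-t^2)^\nu w^2\,dt\le C_\nu\, r^{\max(\nu,2\nu)}\int_{-r}^r(w^2+w_t^2)\,dt .$$
Summing over dyadic shells, the qualitative hypothesis and $\delta\le1/8$ show that $\|\rho^{m'}w\|<\infty$.

Hence $v=\rho^{m'}J_\varepsilon w$ is a smooth vector for the group action: all products of generators map it into $L^2$. The generators are skew-symmetric on such vectors, so no boundary terms arise. We have
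$$-\rho^{m'+2}\Box J_\varepsilon w=\big(S^2+\mathcal L+m'(m'-d+1)\big)v-(2m'-d+1)Sv .$$
The first operator is symmetric and commutes with $S$. Pairing with $Sv$ gives
$$\|\rho^{m'}(S+m')J_\varepsilon w\|\le\frac Cm\|\rho^{m'}J_\varepsilon(\rho^2\Box w)\| .$$

For $r\ge1$ and $m''\in\{m,m-\kappa\}$ we have $\rho^{m'+2}r^{-2-3\delta}\le(\rho/r)^{3/2}\rho^{m''}$. The operators $S+m'$ for the two values of $m'$ differ by the constant $\delta$. Combining the two estimates with (B.1), we get
$$\big\|\min(\rho^\delta,\rho^{2\delta})\,\rho^mJ_\varepsilon w\big\|\le\frac{CB}m\|w\|_{m''}+C\varepsilon^{-\frac{d+1}2}\{r^2H\}_{1,m+3\delta}.\tag{B.2}$$

*Step 3: removing the smoothing.* On $\mathcal C\cap\{2^j\le r<2^{j+1}\}$, $j\ge0$, write
$$w=J_{\varepsilon_j}w+(w-J_{\varepsilon_j}w),\qquad\varepsilon_j=2^{-2\kappa j}\varepsilon .$$
For the first term use (B.2), together with
$$(\rho/r)^{3/2}\le2^{-\delta j}\min(\rho^\delta,\rho^{2\delta}),\qquad \varepsilon_j^{-\frac{d+1}2}=2^{\delta j/2}\varepsilon^{-\frac{d+1}2}.$$
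For the second term, note that the generators have length $O(r)$ in $\mathcal C$. Integrating along their flows, and splitting into shells as for (4.6), bounds its contribution to $\|w\|_m$ by $Cm\,\varepsilon_j2^{\kappa j}\{r\partial w\}_{2,m-\kappa}$. Both contributions are summable in $j$, and the lemma follows. ∎

## References

1. S. Alexakis, V. Schlue, Non-existence of time-periodic vacuum space-times, J. Differential Geom. 108 (2018).
2. S. Alexakis, A. Shao, Global uniqueness theorems for linear and nonlinear waves, J. Funct. Anal. 269 (2015).
3. H. Bahouri, P. Gérard, High frequency approximation of solutions to critical nonlinear wave equations, Amer. J. Math. 121 (1999).
4. H. Bahouri, J. Shatah, Decay estimates for the critical semilinear wave equation, Ann. Inst. H. Poincaré Anal. Non Linéaire 15 (1998).
5. A. Bulut, M. Czubak, D. Li, N. Pavlović, X. Zhang, Stability and unconditional uniqueness of solutions for energy critical wave equations in high dimensions, Comm. Partial Differential Equations 38 (2013).
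6. X. Chen, J. Holmer, S. Shen, A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation, arXiv:2611.17291.
7. M. Christ, A. Kiselev, Maximal functions associated to filtrations, J. Funct. Anal. 179 (2001).
8. T. Duyckaerts, C. Kenig, F. Merle, Classification of radial solutions of the focusing, energy-critical wave equation, Camb. J. Math. 1 (2013).
9. T. Duyckaerts, J. Yang, Scattering to a stationary solution for the superquintic radial wave equation outside an obstacle, arXiv:1910.00811.
10. J. Ginibre, G. Velo, The global Cauchy problem for the nonlinear Klein–Gordon equation, Math. Z. 189 (1985); Generalized Strichartz inequalities for the wave equation, J. Funct. Anal. 133 (1995).
11. H. Jia, B. Liu, G. Xu, Long time dynamics of defocusing energy critical 3+1 dimensional wave equation with potential in the radial case, arXiv:1403.5696.
12. H. Jia, B. Liu, W. Schlag, G. Xu, Generic and non-generic behavior of solutions to the defocusing energy critical wave equation with potential in the radial case, arXiv:1506.04763.
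13. H. Jia, B. Liu, W. Schlag, G. Xu, Global center stable manifold for the defocusing energy critical wave equation with potential, arXiv:1706.09284.
14. C. Kenig, F. Merle, Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation, Acta Math. 201 (2008).
15. C. Kenig, A. Ruiz, C. Sogge, Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators, Duke Math. J. 55 (1987).
16. K. Nakanishi, Scattering theory for the nonlinear Klein–Gordon equation with Sobolev critical power, Internat. Math. Res. Notices (1999); Unique global existence and asymptotic behaviour of solutions for wave equations with non-coercive critical nonlinearity, Comm. Partial Differential Equations 24 (1999).
17. R. Shen, Inward/outward energy theory of non-radial solutions to 3D semi-linear wave equation, arXiv:1910.09805.
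18. J. Shatah, M. Struwe, Well-posedness in the energy space for semilinear wave equations with critical growth, Internat. Math. Res. Notices (1994).
19. W. Strauss, On weak solutions of semi-linear hyperbolic equations, An. Acad. Brasil. Ciênc. 42 (1970).
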